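\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\eps}{\varepsilon}
\newcommand{\heta}{\hat\eta}

\title{The solution of the ambidextrous moving sofa problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2016 Romik constructed a planar shape of area $1.644955\ldots$ that can turn
right-angled corners in both directions in a hallway of unit width, and proposed
it as the largest such shape. We prove that it is the largest, and that no other
connected shape has the same area. Nothing is assumed about the symmetry or
regularity of a competing shape, or about the way it rotates. The proof splits
the area into two terms, one for each turn, and bounds each of them sharply by
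means of a positive definite quadratic form. The numerical work can be done on a
pocket calculator.
\end{abstract}

\section{Introduction}

\subsection{Background: sofas that turn both ways}

Moser's \textbf{moving sofa problem} \cite{moser} concerns the largest planar
shape that can be carried around a right-angled corner in a hallway of width $1$.
After early bounds by Hammersley \cite{hammersley}, Gerver \cite{gerver} found a
shape of area $2.2195\ldots$. Kallus and Romik \cite{kr} proved the upper bound
$2.37$ with the help of a computer, and in a 2024 preprint Baek \cite{baek}
showed that Gerver's shape is optimal.

A variant going back to Conway and others (see \cite{stewart}) is the
\textbf{ambidextrous moving sofa problem}:

\begin{quote}
\textit{How large can a shape be if it must get around both a right turn and a
left turn?}
\end{quote}

Maruyama \cite{maruyama} and Gibbs \cite{gibbs} studied this question
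numerically. Romik \cite{romik} derived from conditions of local optimality an
explicit candidate $\Sigma$, of area
\[
\Delta=\sqrt[3]{3+2\sqrt2}+\sqrt[3]{3-2\sqrt2}-1+\beta=1.644955\ldots,
\]
where $\beta=\arctan\big[\tfrac12\big(\sqrt[3]{\sqrt2+1}-\sqrt[3]{\sqrt2-1}\,\big)\big]$.
He showed that $\Sigma$ is the only shape that satisfies his differential
equations together with certain assumptions on symmetry and contact points, and
he left open even its local optimality. The only upper bounds we have found in
the literature are those inherited from the one-sided problem (see
\cite[Section~5]{kr}), the best of which is Baek's $2.2195\ldots$.

\subsection{Main result: the shape $\Sigma$ is optimal}

The hallway is $L=L_{\rm horiz}\cup L_{\rm vert}$, where
$L_{\rm horiz}=(-\infty,1]\times[0,1]$ and $L_{\rm vert}=[0,1]\times(-\infty,1]$.
A compact set $S\subset\R^2$ \textbf{turns right} if some continuous family of
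rigid motions, starting with a translation, carries it from $L_{\rm horiz}$ to
$L_{\rm vert}$ inside $L$. We call $S$ \textbf{ambidextrous} if both $S$ and $S'$
turn right, where $S'$ is the image of $S$ under one of the maps
\[
(x,y)\mapsto(x,-y)\qquad\text{or}\qquad(x,y)\mapsto(-x,-y).
\]
The first choice describes a sofa that can turn either way from one starting
position. The second describes a sofa passing through a Z-shaped hallway with a
long middle section. We allow either choice, and write $|S|$ for area.

\begin{thm}\label{thm:main}
Every ambidextrous set $S$ satisfies $|S|\le\Delta$. If $S$ is connected,
equality holds exactly when $S$ is a translate of $\Sigma$.
\end{thm}

\subsection{Ideas of the proof}

From Gerver \cite{gerver} we take the view of a sofa as a subset of rotating
hallways. From Baek \cite{baek0,baek} we take the strategy of bounding the area
by a quadratic functional, and the description of the region carved out by the
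inner walls in terms of a central ``core'' and two ``tails''. We do not use his
theorems, and we do not need to study a maximizer. Three further ideas are
involved.

\begin{itemize}
\item The two turns can be separated. We measure the middle half of the sofa by
the inner walls and its two outer quarters by the outer walls. This reduces the
problem to a sharp inequality for a single turn (Section~\ref{sec:walls}).
\item The inner corner of the hallway need not move monotonically. In place of
Baek's injectivity condition, we make its horizontal coordinate monotone by hand
and estimate the cost (Sections~\ref{sec:test} and~\ref{sec:form}).
\item A sofa that rotates by less than $\pi/2$ lies in a second strip. That strip
removes more area than the missing hallways would have
(Lemma~\ref{lem:rotation}).
\end{itemize}

The errors in these steps are controlled by a rough estimate that uses only the
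hallway at angle $\pi/4$ (Section~\ref{sec:apriori}), the position that also
underlies Hammersley's upper bound.

\section{Walls, corners and a one-sided inequality}\label{sec:walls}

Throughout, $s=\sin t$, $c=\cos t$, $\bmu_t=(c,s)$, $\bnu_t=(-s,c)$ and
$a_\pm=\max(\pm a,0)$. All sofas are placed in the strip $|y|\le1/2$. The first
lemma is a standard argument (compare \cite{gerver}).

\begin{lem}\label{lem:angle}
If $S$ turns right and $|S|\ge\Delta$, there is $\omega\in(0,\pi/2]$ with
$\cos\omega\le1/\Delta$ such that:
\begin{enumerate}
\item[(i)] for $0<t\le\omega$, no points $\mathbf z,\mathbf p,\mathbf q\in S$
satisfy both $\langle\mathbf p-\mathbf z,\bmu_t\rangle>1$ and
$\langle\mathbf q-\mathbf z,\bnu_t\rangle>1$;
\item[(ii)] the width of $S$ in the direction $\bmu_\omega$ is at most $1$.
\end{enumerate}
\end{lem}

\begin{proof}
When $S$ has rotated clockwise by $t$, it lies in a translate of
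\[
\{\mathbf z:0\le\max(\langle\mathbf z,\bmu_t\rangle,\langle\mathbf z,\bnu_t\rangle)\le1\},
\]
which gives (i) for that $t$. For $t=-\pi/4$ this set meets every horizontal line
in length $\sqrt2<\Delta$, so the angle stays above $-\pi/4$. At the final angle
$t_1$ the width of $S$ in the direction $\bmu_{t_1}$ is at most $1$. Intersecting
two strips gives $|\cos t_1|\le1/\Delta<1/\sqrt2$. Take $\omega=\min(t_1,\pi/2)$.
\end{proof}

Call a compact subset $S$ of the strip \textbf{admissible} if its projection to
the $x$-axis is an interval $[-\ell,\ell]$ and it satisfies (i) and (ii) for some
such $\omega$. Note that $\omega>\pi/4$. Let $y^+(x)$ and $y^-(x)$ be the largest
and smallest $y$ with $(x,y)\in S$. Put $I=[-\ell/2,\ell/2]$ and
\[
\Phi(S)=\int_{[-\ell,\ell]\setminus I}y^+\,dx-\int_I y^-\,dx .
\]

\begin{thm}\label{thm:half}
Every admissible set satisfies $\Phi(S)\le\Delta/2$. If equality holds, then $S$
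has the same projection as $\Sigma$ (centered at the origin), $y^+\le y^+_\Sigma$
outside $I$, and $y^-\ge y^-_\Sigma$ on $I$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:half}]
The shape $\Sigma$ turns right \cite{romik} and is symmetric in both axes, so it
is ambidextrous in both senses. Let $S$ be ambidextrous with $|S|\ge\Delta$. If
$S$ is connected, we may center it horizontally so that $S$ and $S'$ are both
admissible. Then
\[
|S|\le\int_{-\ell}^{\ell}(y^+-y^-)\,dx=\Phi(S)+\Phi(S')\le\Delta .
\]
Equality holds throughout, and the equality statement for $S$ and $S'$ gives
$S\subseteq\Sigma$. Since $S$ is closed and $\Sigma$ is the closure of its
interior, $S=\Sigma$.

In general, let $\Pi$ be the projection of $S$. Close its gaps by replacing each
$x$ with the measure of $\Pi\cap(-\infty,x]$. This does not decrease the area. It
also preserves (i) and (ii) for both $S$ and $S'$: inside the strip, each of the
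inequalities in (i) forces the horizontal difference to contribute positively,
and closing gaps only shortens horizontal differences. The same is true of a
violation of (ii). The displayed bound now applies.
\end{proof}

The rest of the paper proves Theorem~\ref{thm:half}. Fix an admissible $S$, and
define
\begin{align*}
k(t)&=\max\{y-(\ell-x)\cot t:\ (x,y)\in S,\ x\ge\ell/2\},\\
\tilde k(t)&=\max\{y-(\ell+x)\tan t:\ (x,y)\in S,\ x\le-\ell/2\}.
\end{align*}
Write $k(\pi/2)=\frac12-\eps$ and $\tilde k(0)=\frac12-\tilde\eps$, so that
$\eps,\tilde\eps\ge0$. The function $k$ is bounded, nondecreasing, and convex as
a function of $\cot t$. For almost every $t$, the number $e=s^2k'\in[0,\ell/2]$
is the value of $\ell-x$ at the maximum. Similarly put $\tilde e=-c^2\tilde k'$.
The \textbf{mirror symmetry} $x\mapsto-x$, $t\mapsto\pi/2-t$ exchanges quantities
with and without a tilde.

On $[0,\ell/2]$ the function $z\mapsto y^+(\ell-z)$ lies below the concave
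nondecreasing function $f(z)=\inf_t\,(k(t)+z\cot t)$. The slope of $f$ exceeds
$\cot t$ on $(0,e(t))$, so $\int zf'\,dz=\frac12\int e^2/s^2\,dt$. Hence
\[
\int_{\ell/2}^{\ell}y^+dx\le\frac\ell2\,k(\pi/2)-\frac12\int_0^{\pi/2}\frac{e^2}{s^2}\,dt .
\]
Adding the mirror inequality gives
\begin{equation}\label{eq:caps}
\Phi(S)\le\ell-\frac\ell2(\eps+\tilde\eps)
-\frac12\int_0^{\pi/2}\Big(\frac{e^2}{s^2}+\frac{\tilde e^2}{c^2}\Big)dt
-\int_I\big(y^-+\tfrac12\big)dx .
\end{equation}

The \textbf{inner walls} at angle $t$ are the graphs of
\[
b_t(x)=k(t)+(\ell-x)\cot t-\frac1s,\qquad
d_t(x)=\tilde k(t)+(\ell+x)\tan t-\frac1c .
\]
Conditions (i) and (ii) give
\begin{equation}\label{eq:walls}
y^-\ge\min(b_t,d_t)\quad(0<t<\omega),\qquad y^-\ge b_\omega,\qquad y^-\ge-\tfrac12 .
\end{equation}
The walls meet at the \textbf{corner} $(X(t),Y(t))$, where
\begin{equation}\label{eq:corner}
\begin{aligned}
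X&=(k-\tilde k)sc+\ell\cos2t-c+s,\\
Y&=ks^2+\tilde kc^2+\ell\sin2t-s-c .
\end{aligned}
\end{equation}
We have $b_t(x)\le d_t(x)$ exactly when $x\ge X(t)$.

\section{The shape $\Sigma$}\label{sec:sigma}

We recall the description of $\Sigma$ from \cite[Sections 5 and 6]{romik}, with
its center moved to the origin. A star marks quantities belonging to $\Sigma$.
Put
\begin{gather*}
\beta'=\frac\pi2-\beta,\qquad \tau_0=\frac\pi4-\beta,\qquad
\tau=t-\beta,\qquad\phi=\frac\pi4-t,\\
M=\frac1{\sin(\beta/2+\pi/8)},\qquad \ell_*=\frac1{3\sin\beta}.
\end{gather*}
Numerically, $\beta\approx0.289654$, $\tau_0\approx0.495744$,
$M\approx1.953078$ and $\ell_*\approx1.167050$. Define
\[
\rho(t)=\begin{cases}\frac M2\cos(t/2+\pi/8)&\text{if }\beta\le t\le\beta',\\[2pt]
\frac12&\text{if }\beta'<t\le\pi/2,\end{cases}
\qquad\tilde\rho(t)=\rho(\pi/2-t).
\]
The function $\rho$ is nonincreasing and less than $1$.

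Over $[\ell_*/2,\ell_*]$, the upper boundary of $\Sigma$ is the arc
$\mathbf A(t)$, $\beta\le t\le\pi/2$. It satisfies $\mathbf A'=\rho\bnu_t$ and
runs from $(\ell_*,0)$ to $(\ell_*/2,1/2)$. Thus $e_*=0$ on $(0,\beta]$, and
\begin{equation}\label{eq:estar}
e_*'=\rho s\ \text{ on }[\beta,\pi/2],\qquad e_*(\pi/2)=\frac{\ell_*}2,\qquad
\int_\beta^{\pi/2}\rho c\,dt=\frac12 .
\end{equation}

Over $[-\ell_*/2,\ell_*/2]$, the lower boundary consists of three arcs. The first
is the \textbf{right tail} $\mathbf B=(B_1,B_2)=\mathbf A-\bmu_t$,
$\beta\le t\le\pi/2$, and the second is its mirror image. The third is the
\textbf{core}, traced for $\beta\le t\le\beta'$ by the corner
\[
X_*=\tfrac{2M}3\sin\tfrac{3\phi}2-\sqrt2\sin\phi,\qquad
Y_*=\tfrac{2M}3\cos\tfrac{3\phi}2-\sqrt2\cos\phi .
\]
The core starts at $\mathbf B(\beta)$ and satisfies
\begin{equation}\label{eq:balance}
(X_*',Y_*')=-(2\tilde\rho-1)\bmu_t+(2\rho-1)\bnu_t ,
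\end{equation}
which is Gerver's balance condition in this setting. For $\Sigma$ there is
equality in \eqref{eq:caps}, so
\begin{equation}\label{eq:half}
\frac\Delta2=\ell_*-\int_\beta^{\pi/2}\frac{e_*^2}{s^2}\,dt-N_*,\qquad
N_*=\int_{-\ell_*/2}^{\ell_*/2}\big(y^-_\Sigma+\tfrac12\big)dx .
\end{equation}

We need a few elementary bounds. For $\beta\le t\le\pi/4$, concavity and the
values at the endpoints give
\begin{equation}\label{eq:speed}
\begin{aligned}
-X_*'&=M\cos\tfrac{3\phi}2-\sqrt2\cos\phi\ge0.193+0.696\tau,\\
Y_*'-X_*&=\tfrac M3\sin\tfrac{3\phi}2\ge0.88\phi .
\end{aligned}
\end{equation}
Consequently
\begin{equation}\label{eq:Z}
Z(\tau):=X_*(\beta)-X_*(\beta+\tau)\ge0.193\tau+0.348\tau^2
\qquad(0\le\tau\le\tau_0).
\end{equation}
Let $W(t)=B_1(t)-B_1(\beta)$. The derivative $W'=(1-\rho)s$ is increasing, and
$W(\pi/4)=0.0607\ldots$, $W'(\pi/4)=0.2188\ldots$. Therefore
\begin{equation}\label{eq:W}
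W(\pi/4+\psi)\ge0.06+0.218\sin\psi\qquad(0\le\psi\le\pi/4).
\end{equation}

\section{A first estimate from a single hallway}\label{sec:apriori}

From now on we assume that $\Phi(S)\ge\Delta/2$. In particular
$\ell\ge\Delta/2$, by \eqref{eq:caps}. Put
\[
w=\frac{\sqrt2-1}2,\qquad m=\frac\ell2-w>0,\qquad
\Lambda=0.1057-0.576(\ell-\sqrt2)^2 .
\]
We compare $S$ with a rectangle whose upper corners are cut off at $45^\circ$.
Its data are $k_0=\frac12-m\min(1,\cot t)$ and $e_0=m\mathbf 1_{t>\pi/4}$,
together with their mirror images. Let
\[
E=\frac12\int_0^{\pi/2}\Big(\frac{(e-e_0)^2}{s^2}
+\frac{(\tilde e-\tilde e_0)^2}{c^2}\Big)dt .
\]

\begin{lem}\label{lem:one}
We have $0.985<\ell<1.8426$, $\Lambda>0$ and $E+w(\eps+\tilde\eps)\le\Lambda$.
\end{lem}

\begin{proof}
Let $a=m-\eps-\int_{\pi/4}^{\pi/2}e/s^2\,dt$, let $\tilde a$ be its mirror image,
and let $j=a+\tilde a$. The walls at $t=\pi/4$ meet the line $y=-1/2$ at $x=m+a$
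and $x=-m-\tilde a$. The triangle under them has area
$(m+j/2)_+^2\ge m^2+mj+j_+^2/4$. With $o=(a-w)_+$ and $\tilde o=(\tilde a-w)_+$,
at most $(o^2+\tilde o^2)/2$ of this area lies outside $I$. Inserting this in
\eqref{eq:caps} and completing squares gives
\begin{equation}\label{eq:one}
E+w(\eps+\tilde\eps)+\frac{j_+^2}4-\frac{o^2+\tilde o^2}2\le\Lambda_0,
\end{equation}
where
\[
\Lambda_0=\ell-2m^2-\frac\Delta2=0.09173\ldots-\frac{(\ell-\sqrt2)^2}2 .
\]
By the Cauchy--Schwarz inequality,
$E\ge\frac12(a+\eps)^2+\frac12(\tilde a+\tilde\eps)^2$. Considering $a\le w$ and
$a>w$ separately, we find
\[
\tfrac12(a+\eps)^2+w\eps-\tfrac12o^2\ge\big(w|a|-\tfrac12w^2\big)_+ .
\]
So \eqref{eq:one} gives $\Lambda_0\ge0$, which is the bound on $\ell$, and also
$|a|+|\tilde a|\le\Lambda_0/w+w$. If $o+\tilde o>0$, then
$o+\tilde o\le\frac12(j+|a|+|\tilde a|)-w$. In all cases, therefore,
$o+\tilde o\le j_+/2+(\Lambda_0-w^2)_+/(2w)$, and
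\[
\frac{o^2+\tilde o^2}2\le\frac{j_+^2}4+\frac{(\Lambda_0-w^2)_+^2}{4w^2}
\le\frac{j_+^2}4+0.152\Lambda_0 .
\]
Now \eqref{eq:one} gives $E+w(\eps+\tilde\eps)\le1.152\Lambda_0<\Lambda$.
\end{proof}

\begin{lem}\label{lem:bounds}
The following bounds and their mirror images hold.
\begin{enumerate}
\item[(a)] $X(t)\le X(\pi/4)+W(t)$ for $\pi/4\le t<\pi/2$.
\item[(b)] $X(t')-X(t)\le0.915\sqrt\Lambda+0.005$ and $X(t)\ge-0.359$ for
$\beta\le t\le t'\le\pi/4$.
\item[(c)] $b_t(x)+\frac12\le0.6-\eps-\tilde\eps$ for $x\ge\ell/2-0.0288$ and
$0<t\le\pi/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X_0$ be given by \eqref{eq:corner} with $k_0,\tilde k_0$ in place of
$k,\tilde k$. Then $X_0(\pi/4)=0$, and $X^\circ=X-X_0$ equals
\[
X^\circ(t)=sc\Big(\tilde\eps-\eps-\int_t^{\pi/2}\frac{e-e_0}{\sin^2}
+\int_0^t\frac{\tilde e-\tilde e_0}{\cos^2}\Big).
\]
For $t\le t'$ put $D=\frac12|\sin2t'-\sin2t|$, $s'=\sin t'$ and $c'=\cos t'$.
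Apply the Cauchy--Schwarz inequality to the integrals in
$X^\circ(t')-X^\circ(t)$. The squared norm of the kernel is
\[
sc+s'c'-2scs'c'(\cot t'+\tan t)=\tfrac12\sin2(t'-t),
\]
so $|X^\circ(t')-X^\circ(t)|\le\sqrt{E\sin2(t'-t)}+(\eps+\tilde\eps)D$. By
Lemma~\ref{lem:one}, for every $\vartheta>0$ with $\vartheta w\ge D$,
\begin{equation}\label{eq:dev}
|X^\circ(t')-X^\circ(t)|\le\vartheta\Lambda+\frac{\sin2(t'-t)}{4\vartheta}.
\end{equation}
The choice $\vartheta=1/(2w)$ is always allowed. It bounds the left side by
$2.4143\Lambda+0.1036<0.359$.

\medskip\noindent
(a) Write $t=\pi/4+\psi$ and $n=\ell-\sqrt2$, so that $|n|<0.43$. For the pair
$\pi/4,t$ we have $D=\sin^2\psi$. By \eqref{eq:corner} and \eqref{eq:W},
\[
W(t)-X_0(t)\ge0.06+g(\psi)\sin\psi,\qquad
g(\psi)=(\tfrac32\ell+w)\cos\psi+m\sin\psi-1.197 .
\]
If $\sin\psi\le0.34$, we may take $\vartheta=0.06/\Lambda$ in \eqref{eq:dev}. It
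then suffices that $g\ge(\Lambda/0.12)\cos\psi$. This holds because
$\cos\psi>0.94$ and
\[
\tfrac32\ell+w-\Lambda/0.12\ge1.4475+1.5n+4.8n^2\ge1.33 .
\]
If $\sin\psi\ge0.34$, take $\vartheta=1/(2w)$. It then suffices that
$g\sin\psi\ge2.4143\Lambda+0.0436$. The function $g$ is concave and is positive
at both ends of this range. So $g\sin\psi$ is log-concave, and we need only check
the two ends. Up to rounding, the difference of the two sides is
\[
0.096+0.537n+1.391n^2\quad\text{at }\sin\psi=0.34,\qquad
0.269+n+1.391n^2\quad\text{at }\psi=\pi/4 .
\]
Both exceed $0.04$.

\medskip\noindent
(b) On $[\beta,\pi/4]$ we have
\begin{align*}
X_0'&=c+s-(\tfrac32\ell+w)\sin2t-m\cos2t\\
&\le c+s-1.684\sin2t-0.285\cos2t\ \le\ 0.084-0.712\tau,
\end{align*}
the last step by convexity. So $X_0\ge0$ on this interval, and
$X_0(t')-X_0(t)\le0.005$. Since $X^\circ(0)=0$, it follows that $X\ge-0.359$. For
the increment we have $D<0.227$ and $\sin2(t'-t)\le\cos2\beta<0.915^2$, and we use
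\eqref{eq:dev} with $\vartheta=0.915/(2\sqrt\Lambda)>1.4$.

\medskip\noindent
(c) By the Cauchy--Schwarz inequality,
\[
k\le k_0+\sqrt{2E\cot t}\le k_0+E/w+\tfrac w2\cot t .
\]
Recall that $a\cot t-1/s\le-\sqrt{1-a^2}$ for $|a|\le1$. For $t\ge\pi/4$ take
$a=\frac32w+0.0288<0.3395$, which gives $b_t(x)+\frac12\le E/w+0.06$. For
$t\le\pi/4$ use $k(t)\le k(\pi/4)$ and $a=\ell/2+0.0288\in[0.52,0.9501]$, which
gives
\[
b_t(x)+\tfrac12\le E/w+1.3395-a-\sqrt{1-a^2}\le E/w+0.08 .
\]
Finally, $E/w\le0.511-\eps-\tilde\eps$ by Lemma~\ref{lem:one}.
\end{proof}

Next we supply the hallways that are missing when $\omega<\pi/2$. Put
\[
\alpha=\frac\pi2-\omega,\qquad\theta=\tan\frac\alpha2,\qquad\kappa_0=\frac{\theta^2}4 .
\]
From $\sin\alpha\le1/\Delta$ we get $\theta<0.339$ and $\kappa_0<0.0288$. Let
$\bar y$ be the supremum of $y^-$ and the functions $b_t$, $\omega\le t\le\pi/2$.
By \eqref{eq:walls}, $\bar y\ge\min(b_t,d_t)$ for all $t\in(0,\pi/2)$.

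\begin{lem}\label{lem:rotation}
We have
\[
\int_I\big(y^-+\tfrac12\big)dx\ge
\int_{-\ell/2+\kappa_0}^{\ell/2}\big(\bar y+\tfrac12\big)dx+\kappa_0^2-\kappa_0\eps .
\]
\end{lem}

\begin{proof}
We may assume $\alpha>0$. The part of $S$ with $x\ge\ell/2$ lies below the lines
$y=1/2$ and $y=b_\omega(x)+1/\sin\omega$. Let $\mathbf p$ be their point of
intersection. The unit circle about $\mathbf p$ is tangent to $y=-1/2$ and to the
graph of $b_\omega$. For $\omega<t<\pi/2$, the graph of $b_t$ lies below the
parallel tangent to the lower half of this circle. Hence the region between $y^-$
and $\bar y$ is contained in the region between the circle and the first two
tangents. Its area is thus at most $\theta-\arctan\theta\le\theta^3/3$.

Since $k(\omega)\ge\frac12-\eps-\frac\ell2\tan\alpha$, we have
$b_\omega(x)+\frac12\ge(\ell/2-x-\theta)\tan\alpha-\eps$. The integral of
$\bar y+\frac12$ over $[-\ell/2,-\ell/2+\kappa_0]$ is therefore at least
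\[
\frac{\theta^3}2\cdot\frac{0.97-\theta}{1-\theta^2}-\kappa_0\eps
\ge0.356\,\theta^3-\kappa_0\eps\ge\frac{\theta^3}3+\kappa_0^2-\kappa_0\eps .\qedhere
\]
\end{proof}

\section{A lower boundary for the sofa}\label{sec:test}

We now compare $S$ with $\Sigma$. Put $r=\ell-\ell_*$, $u=k-k_*$ and
$v=\tilde k-\tilde k_*$, so that $u(\pi/2)=-\eps$ and $v(0)=-\tilde\eps$. On
$[\beta,\beta']$ the displacement of the corner is
\[
(\eta,\zeta)=(X-X_*,\,Y-Y_*)=(us+rc)\bmu_t+(vc+rs)\bnu_t .
\]
These functions are Lipschitz. Subscripts $1$ and $2$ on $\eta$, $\zeta$ and
related functions denote values at $\beta$ and $\beta'$. Direct computation gives
\begin{equation}\label{eq:ids}
\begin{gathered}
\eta=(u-v)sc+r\cos2t,\qquad\zeta'=2\eta+s^2u'+c^2v',\\
\zeta_1=v(\beta)+(\eta_1+r)\tan\beta,\qquad
\zeta_2=u(\beta')-(\eta_2-r)\tan\beta .
\end{gathered}
\end{equation}

Replace $X$ on $[\beta,\beta']$ by the nonincreasing Lipschitz function
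\[
\hat X(t)=\max_{[t,\pi/4]}X\quad(t\le\pi/4),\qquad
\hat X(t)=\min_{[\pi/4,t]}X\quad(t\ge\pi/4),
\]
and put $\heta=\hat X-X_*$ and $\delta=\hat X-X$. We define a function $T(x)$ in
three pieces.
\begin{itemize}
\item \textbf{Core.} Each $x\in[\hat X(\beta'),\hat X(\beta)]$ equals
$\hat X(t)=X(t)$ for some $t$, which is unique for all but countably many $x$.
Set $T(x)=Y(t)$.
\item \textbf{Right tail.} At $x=B_1(t)+\heta_1=\hat X(\beta)+W(t)$, for
$\beta<t\le\pi/2$, set $T(x)=b_t(x)$.
\item \textbf{Left tail.} At $x=-B_1(\pi/2-t)+\heta_2$, for $0\le t<\beta'$, set
$T(x)=d_t(x)$.
\end{itemize}
On the right tail we have $x\ge X(t)$. This follows from the definition of
$\hat X$ when $t\le\pi/4$, and from Lemma~\ref{lem:bounds}(a) when $t\ge\pi/4$.
The mirror statement holds on the left tail. So in the interior of its domain,
$T(x)=\min(b_t(x),d_t(x))$ for some $t$, and hence $T\le\bar y$. The domain is
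$[-\ell/2-\tilde\gamma,\,\ell/2+\gamma]$, where
\[
\gamma=\heta_1-r/2,\qquad\tilde\gamma=-\heta_2-r/2 .
\]
Let $N$ be the integral of $T+\frac12$ over this domain.

\begin{lem}\label{lem:identity}
We have
\begin{equation}\label{eq:main}
\frac\Delta2-\Phi(S)\ge K+J+\frac r2(\eps+\tilde\eps)
+\int_I\big(y^-+\tfrac12\big)dx-N,
\end{equation}
where
\begin{align*}
K&=\frac12\int_\beta^{\pi/2}s^2u'^2\,dt+\frac12\int_0^{\beta'}c^2v'^2\,dt,\\
J&=\int_\beta^{\beta'}(\delta Y_*'+\heta\zeta')\,dt+\heta_1\zeta_1-\heta_2\zeta_2 .
\end{align*}
\end{lem}

\begin{proof}
Let $h=B_2+\frac12$, so that $h'=-(1-\rho)c$ and $h(\pi/2)=0$. On the right tail,
\begin{equation}\label{eq:tail}
T+\tfrac12=h+u+(r-\heta_1)\cot t,\qquad dx=(1-\rho)s\,dt .
\end{equation}
The right tail thus contributes
$\int_\beta^{\pi/2}(1-\rho)(us+rc)\,dt-\heta_1h(\beta)$ to $N-N_*$, and the left
tail contributes the mirror image of this. The area under the core is
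$-\int(Y+\frac12)\,d\hat X$. After an integration by parts, its contribution to
$N-N_*$ is
\[
\int_\beta^{\beta'}(\eta Y_*'-\zeta X_*')\,dt+J+(\heta_1-\heta_2)h(\beta).
\]
By \eqref{eq:balance}, the last integrand equals
$(2\rho-1)(us+rc)+(2\tilde\rho-1)(vc+rs)$. Since $1-\rho=\rho$ on
$[\beta',\pi/2]$, adding the three contributions and using \eqref{eq:estar} gives
\[
N=N_*+\int_\beta^{\pi/2}\rho su\,dt+\int_0^{\beta'}\tilde\rho cv\,dt+r+J .
\]
On the other hand $e=e_*+s^2u'$, so another integration by parts gives
\[
\frac12\int_\beta^{\pi/2}\frac{e^2}{s^2}
=\frac12\int_\beta^{\pi/2}\frac{e_*^2}{s^2}-\frac{\ell_*}2\eps
-\int_\beta^{\pi/2}\rho su+\frac12\int_\beta^{\pi/2}s^2u'^2 .
\]
Substitute this and its mirror image in \eqref{eq:caps}, and use \eqref{eq:half}.
\end{proof}

The domain of $T$ need not lie in $I$, so we shorten the tails. Let
$\kappa_1=\frac12\sin\beta=0.14281\ldots$ and fix $\kappa\in[0,\kappa_1]$. Put
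\[
\chi(t)=(\kappa-c/2)_+,\qquad\sigma=\gamma+\tilde\gamma .
\]
The function $\chi$ vanishes for $t\le\beta'$. Our estimate will be expressed
through the quadratic form
\begin{align*}
Q={}&\int_\beta^{\beta'}\big(0.4\,\eta'^2-0.5\,\eta^2\big)dt
+\frac{\cot\beta}2(\eta_1^2+\eta_2^2)\\
&-r(\eta_1-\eta_2)\cot\beta+2r^2\cot2\beta .
\end{align*}

\begin{lem}\label{lem:key}
For every $\kappa\in[0,\kappa_1]$,
\begin{equation}\label{eq:key}
\begin{aligned}
\frac\Delta2-\Phi(S)\ge{}&Q+\kappa_0^2
-2\int_{\beta'}^{\pi/2}\frac{\chi(\chi-\sigma)}{s^2}\,dt\\
&-0.6\big[(\gamma+\kappa_0-\kappa)_++(\tilde\gamma+\kappa_0-\kappa)_+\big].
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: the ends of the tails.} Remove an interval of length $\kappa$ from
each end of the domain of $T$. Let $R$ and $\tilde R$ be the integrals of
$T+\frac12$ over the right and left intervals. Then remove whatever still lies
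outside $[-\ell/2+\kappa_0,\ell/2]$. This second removal has length at most
$(\gamma-\kappa)_++(\tilde\gamma+\kappa_0-\kappa)_+$, and
Lemma~\ref{lem:bounds}(c) bounds $T$ there. Using $\bar y\ge T$,
$\bar y\ge-\frac12$ and Lemma~\ref{lem:rotation}, we get
\begin{equation}\label{eq:window}
\begin{aligned}
\int_I\big(y^-+\tfrac12\big)dx-N\ge{}&\kappa_0^2-\kappa_0\eps-R-\tilde R\\
&-(0.6-\eps-\tilde\eps)\big[(\gamma-\kappa)_++(\tilde\gamma+\kappa_0-\kappa)_+\big].
\end{aligned}
\end{equation}
On the right interval $dx=d\chi$ and $dh=-\cot t\,d\chi$. Integrating
\eqref{eq:tail} by parts, with all integrals over $[\beta',\pi/2]$, we find
\[
R=-\kappa\eps-\int\chi u'+\frac12\int\frac{\chi^2}{s^2}
+(r-\heta_1)\int\frac\chi{s^2}.
\]
Now use $u(\beta')=-\eps-\int u'$ and
$\frac12s^2u'^2+(\heta_2+\chi)u'\ge-(\heta_2+\chi)^2/(2s^2)$. The result is
\begin{equation}\label{eq:zone}
\frac12\int s^2u'^2-\heta_2u(\beta')+\frac r2\eps-R
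\ge(\kappa-\tilde\gamma)\eps-\frac{\tan\beta}2\heta_2^2
-\int\frac{\chi(\chi-\sigma)}{s^2}.
\end{equation}
The mirror inequality handles $[0,\beta]$.

\medskip\noindent
\emph{Step 2: the core.} Put $U=s^2u'+c^2v'$. Then
\[
s^2u'^2+c^2v'^2=U^2+s^2c^2(u'-v')^2,\qquad
\tfrac12U^2+\heta U\ge-\tfrac12\heta^2 .
\]
Insert these, together with \eqref{eq:ids}, \eqref{eq:window}, \eqref{eq:zone}
and its mirror image, in \eqref{eq:main}. Outside the bracket in
\eqref{eq:window}, the remaining terms in $\eps$ and $\tilde\eps$ are
$(\kappa-\tilde\gamma-\kappa_0)\eps+(\kappa-\gamma)\tilde\eps$. Their negative
parts are absorbed by the $-\eps-\tilde\eps$ in front of that bracket. We obtain
\eqref{eq:key} with $Q$ replaced by
\begin{align*}
F={}&\int_\beta^{\beta'}\Big(\tfrac12s^2c^2(u'-v')^2+\delta Y_*'
+2\eta\heta-\tfrac12\heta^2\Big)dt\\
&+\Big(\heta_1(\eta_1+r)-\tfrac12\heta_1^2
+\heta_2(\eta_2-r)-\tfrac12\heta_2^2\Big)\tan\beta .
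\end{align*}
It remains to show that $F\ge Q$.

Since $u-v=(\eta-r\cos2t)/(sc)$, integration by parts gives
\begin{align*}
\frac12\int_\beta^{\beta'}s^2c^2(u'-v')^2={}&\frac12\int_\beta^{\beta'}(\eta'^2-4\eta^2)\\
&+(\eta_1^2+\eta_2^2+2r^2)\cot2\beta-\frac{2r(\eta_1-\eta_2)}{\sin2\beta}.
\end{align*}
Substituting $\heta=\eta+\delta$, we therefore have
\[
F=Q+0.1\int_\beta^{\beta'}\eta'^2\,dt-V-\tilde V,
\]
where $\tilde V$ is the mirror image of
\[
V=\int_\beta^{\pi/4}\delta\Big(\frac\delta2-\eta-Y_*'\Big)dt
+\delta_1\Big(\frac{\delta_1}2-r\Big)\tan\beta .
\]

\medskip\noindent
\emph{Step 3: the cost of making $X$ monotone.} We show that
$V\le0.1\int_\beta^{\pi/4}\eta'^2$. On $[\beta,\pi/4]$,
Lemma~\ref{lem:bounds}(b) gives $0\le\delta\le0.915\sqrt\Lambda+0.005<0.303$.
Together with \eqref{eq:speed} it also gives
\[
\frac\delta2-\eta-Y_*'=\frac\delta2-X-(Y_*'-X_*)\le0.511-0.88\phi,
\]
and the right side is positive. By the Cauchy--Schwarz inequality and the
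definition of $\Lambda$,
\[
0.4575\sqrt\Lambda+(\sqrt2-\ell)\le\sqrt{0.1057\,(0.4575^2+1/0.576)}<0.4535 .
\]
As $\sqrt2-\ell_*>0.2471$, it follows that $(\delta_1/2-r)\tan\beta\le0.063$.
Next,
\[
\delta(t)\le\int_t^{\pi/4}(X')_+,\qquad
(X')_+=(\eta'-|X_*'|)_+\le\frac{\eta'^2}{4|X_*'|}.
\]
Changing the order of integration and using \eqref{eq:speed} again, we get
\[
V\le\int_\beta^{\pi/4}
\frac{0.063+0.075\tau+0.44\tau^2}{4(0.193+0.696\tau)}\,\eta'^2\,dt .
\]
The fraction is less than $0.1$ at $\tau=0$ and at $\tau=\tau_0$. Its numerator
is convex and its denominator is linear, so it is less than $0.1$ in between.
The same argument applies to $\tilde V$.
\end{proof}

\section{The quadratic form and the end of the proof}\label{sec:form}

\begin{lem}\label{lem:form}
The form $Q$ is positive definite in $(\eta,r)$. For $\tau,\tau'\in[0,\tau_0]$,
\begin{align}
\big(\eta(\beta+\tau)-r/2\big)^2&\le(0.625+1.85\tau)\,Q,\label{eq:Q1}\\
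\big(\eta(\beta+\tau)-\eta(\beta'-\tau')-r\big)^2
&\le\big(1.36+2.45(\tau+\tau')\big)\,Q.\label{eq:Q2}
\end{align}
The mirror image of \eqref{eq:Q1} holds as well.
\end{lem}

\begin{proof}
Let $Q^\circ$ be the form $Q$ with $r=0$. Put
\[
\lambda=\sqrt5/2,\qquad
\psi_0=\lambda\tau_0+\arctan(0.8\lambda\tan\beta)\approx0.81477 .
\]
The Euler--Lagrange equation is $\eta''+\lambda^2\eta=0$. Its solutions
$\sin(\psi_0-\lambda\phi)$ and $\sin(\psi_0+\lambda\phi)$ satisfy the natural
boundary conditions of $Q^\circ$ at $\beta$ and at $\beta'$, respectively. Since
$\psi_0<\pi/2$, the form $Q^\circ$ is positive definite. Its Green's function is
\[
G(\phi,\phi')=\frac{\sin(\psi_0-\lambda\phi)\sin(\psi_0+\lambda\phi')}
{0.4\lambda\sin2\psi_0}>0\qquad(\phi\ge\phi').
\]
For fixed $r$, the minimizer of $Q$ is $c_0r\sin\lambda\phi$, and the minimum is
$c_1r^2$, where
\begin{align*}
c_0&=\frac{\cot\beta}{0.8\lambda\cos\lambda\tau_0+\cot\beta\sin\lambda\tau_0}
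\approx1.32806,\\
c_1&=2\cot2\beta-c_0\cot\beta\sin\lambda\tau_0\approx0.71199 .
\end{align*}
Writing $\eta=c_0r\sin\lambda\phi+\eta^\circ$, we thus have
$Q=c_1r^2+Q^\circ(\eta^\circ)$.

Put $a=\sin\lambda(\tau_0-\tau)$, which decreases from $a_0\approx0.52631$ to $0$.
By the Cauchy--Schwarz inequality, \eqref{eq:Q1} holds with the coefficient
\[
G(\phi,\phi)+(c_0a-\tfrac12)^2/c_1\approx1.537-1.865a+0.237a^2 .
\]
Because $G>0$, \eqref{eq:Q2} holds with the sum, over $\tau$ and $\tau'$, of the
coefficients
\[
G(\phi,\phi)+2(c_0a-\tfrac12)^2/c_1\approx1.888-3.731a+2.714a^2 .
\]
Both polynomials are convex and decreasing on $[0,a_0]$, and
$a\ge a_0(1-\tau/\tau_0)$. So each is bounded by the linear function of $\tau$
with the same endpoint values. These values are $0.621$ and $1.537$ for the first
polynomial, and $0.676$ and $1.888$ for the second, to three decimals. The stated
bounds follow.
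\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Choose $\tau,\tau'\in[0,\tau_0]$ with $\hat X(\beta)=X(\beta+\tau)$ and
$\hat X(\beta')=X(\beta'-\tau')$. Then
\begin{equation}\label{eq:gamma}
\gamma=\eta(\beta+\tau)-\frac r2-Z(\tau),\qquad
\tilde\gamma=-\eta(\beta'-\tau')-\frac r2-Z(\tau').
\end{equation}
Also $\gamma\ge\eta_1-r/2$ and $\tilde\gamma\ge-\eta_2-r/2$. For $\kappa=\kappa_1$,
elementary integration gives
\[
2\int\frac{\chi^2}{s^2}\,dt=0.00393\ldots,\qquad
2\int\frac\chi{s^2}\,dt=h_0:=1-\cos\beta=0.04165\ldots .
\]
For smaller $\kappa$, the function $\chi$ is at most $\kappa/\kappa_1$ times its
value for $\kappa_1$. The two quantities are then at most $0.2\kappa^2$ and
$0.3\kappa$. Note also that $\kappa_1-\kappa_0>0.114$. Since \eqref{eq:key} is
symmetric in $\gamma$ and $\tilde\gamma$, there are three cases to consider.

\bigskip\noindent$\bullet$
\textbf{Case 1:} $\gamma,\tilde\gamma\le\kappa_1-\kappa_0$.
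Take $\kappa=\kappa_0+\max(0,\gamma,\tilde\gamma)$, so that the bracket in
\eqref{eq:key} vanishes. Lemma~\ref{lem:form} gives
$\kappa\le\kappa_0+1.25\sqrt Q$ and $\sigma_-\le1.17\sqrt Q$. Therefore
\[
\frac\Delta2-\Phi(S)\ge Q+\kappa_0^2-0.2\kappa^2-0.3\kappa\sigma_-
\ge0.24\,Q-0.86\,\kappa_0\sqrt Q+0.8\,\kappa_0^2 .
\]
The right side is positive unless $Q=\kappa_0=0$.

\bigskip\noindent$\bullet$
\textbf{Case 2:} $\tilde\gamma\le\kappa_1-\kappa_0<\gamma$.
Take $\kappa=\kappa_1$. By \eqref{eq:Q1} we have
$\tilde\gamma\ge-\sqrt{0.625\,Q}$. Using also \eqref{eq:gamma} and \eqref{eq:Z},
\begin{align*}
\frac\Delta2-\Phi(S)&\ge Q+0.0644-(0.6-h_0)\gamma+h_0\tilde\gamma\\
&\ge Q-0.6\sqrt{(0.625+1.85\tau)Q}+0.0644+0.558\,Z(\tau)\\
&\ge0.0644-0.09(0.625+1.85\tau)+0.558\,Z(\tau)\\
&\ge0.008-0.059\tau+0.194\tau^2>0 .
\end{align*}

\bigskip\noindent$\bullet$
\textbf{Case 3:} $\gamma,\tilde\gamma>\kappa_1-\kappa_0$.
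Take $\kappa=\kappa_1$ again. By \eqref{eq:gamma}, \eqref{eq:Q2} and \eqref{eq:Z},
\begin{align*}
\frac\Delta2-\Phi(S)&\ge Q+0.1328-(0.6-h_0)(\gamma+\tilde\gamma)\\
&\ge0.1328-0.078\big(1.36+2.45(\tau+\tau')\big)+0.558\big(Z(\tau)+Z(\tau')\big)\\
&\ge\sum_{z=\tau,\tau'}\big(0.013-0.084z+0.194z^2\big)>0 .
\end{align*}

\bigskip
We assumed that $\Phi(S)\ge\Delta/2$. So Case~1 holds with $Q=\kappa_0=0$, and
$\Phi(S)=\Delta/2$. This proves the inequality.

It also shows that $\omega=\pi/2$, $r=0$ and $X=X_*$ on $[\beta,\beta']$. Then
$J=0$, the domain of $T$ is $I$, and $T\le\bar y=y^-$. Inequality \eqref{eq:main}
now reads
\[
0\ge K+\int_I(y^--T)\,dx .
\]
Hence $K=0$ and $y^-=T$ almost everywhere. Thus $u=-\eps$ on $[\beta,\pi/2]$ and
$v=-\tilde\eps$ on $[0,\beta']$, and $\eta=0$ gives $\eps=\tilde\eps$. It follows
that $T=y^-_\Sigma-\eps$. Since $y^-\ge-\frac12$, while $y^-_\Sigma$ tends to
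$-\frac12$ at the ends of $I$, we must have $\eps=0$. So $y^-\ge y^-_\Sigma$ on
$I$. Finally, $k=k_*$ on $[\beta,\pi/2]$ and $\tilde k=\tilde k_*$ on
$[0,\beta']$, which gives $y^+\le y^+_\Sigma$ outside $I$.
\end{proof}

\section{Open problems}

We end with three questions that the proof leaves open.

\begin{enumerate}
\item How close to $\Sigma$ must a connected ambidextrous sofa of area
$\Delta-\eps$ be? What is the best power of $\eps$ in such an estimate?

\item What is the largest shape that can turn completely around in a T-junction?
It is suggested in \cite{romik} that the answer may again be $\Sigma$. A motion
in a T-junction need not stay inside an L-shaped hallway, so
Theorem~\ref{thm:main} does not apply directly.

\item Is there an analogue of Theorem~\ref{thm:half} for corners of other angles?
The one-sided problem for such corners has been studied numerically by He
\cite{he}.
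\end{enumerate}

\end{document}
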